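# A threshold of ln n for quadratic programming over the hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ε > 0, we prove that it is NP-hard to approximate $\max_{x\in\{\pm1\}^n}\sum_{i<j}w_{ij}x_ix_j$ within a factor $(1-\varepsilon)\ln n$. This matches the Grothendieck constant of the complete graph, including the leading constant. So, unless P = NP, the basic semidefinite relaxation is asymptotically optimal among all polynomial-time algorithms. The same construction gives the sharp thresholds $\ln n$ for the Max-Cut surplus, $2\ln k$ for $k$-partite graphs, and $\sqrt{2\ln N}$ for the width of $N$ points in Euclidean space.

## 1. Introduction

For real weights $w$ on the edges of a graph $G$ with $n$ vertices, let

$$
\mathrm{ip}(w)=\max_{x\in\{\pm1\}^n}\sum_{ij\in E(G)}w_{ij}x_ix_j,\qquad
\mathrm{sdp}(w)=\max_{\|u_i\|=1}\sum_{ij\in E(G)}w_{ij}\langle u_i,u_j\rangle .
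$$

Computing $\mathrm{ip}(w)$ is the problem *Max-QP*. The *Grothendieck constant* of $G$ is $\kappa(G)=\sup_{w\ne0}\mathrm{sdp}(w)/\mathrm{ip}(w)$ [AMMN]. It is the least dilation of the cut polytope that contains the elliptope. Laurent and Varvitsiotis [LV] computed it for $K_5$-minor-free graphs and showed that clique-web inequalities have bounded gap.

The constant $\kappa$ measures the loss of one particular relaxation. We ask whether any efficient method loses less.

### Previous results

*Algorithms and integrality gaps.* Nemirovski, Roos and Terlaky [NRT], Megretski [Me], and Charikar and Wirth [CW] gave $O(\log n)$-approximations for Max-QP. Alon, Makarychev, Makarychev and Naor [AMMN] proved that $\kappa(K_n)=\Theta(\log n)$, and that $\kappa(G)=O(\log k)$ for $k$-partite $G$. Wu and Yang [WY] recently found the leading constants: $\kappa(K_n)=(1+o(1))\ln n$, and the supremum over $k$-partite graphs is $(2+o(1))\ln k$.

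*Hardness.* Arora, Berger, Hazan, Kindler and Safra [ABHKS] proved hardness within $(\log n)^\gamma$ for some $\gamma>0$. Khot and Safra [KS] obtained $(\log n)^{1/6-o(1)}$. The best bound I know of is $(\log n)^{1-o(1)}$, due to Minzer and Zheng [MZ]. All three results assume that NP has no quasi-polynomial-time algorithms. Khot and O'Donnell [KO] excluded every constant factor under the Unique Games Conjecture, even for the Max-Cut surplus.

*Geometry.* The largest Euclidean norm on an intersection of $N$ symmetric slabs, and the width of a set of $N$ points, can be approximated within $O(\sqrt{\log N})$ [NRT]. Brieden [B] proved that every constant factor is NP-hard. Varadarajan, Venkatesh, Ye and Zhang [VVYZ] proved hardness within $(\log N)^\delta$ for some $\delta>0$, under quasi-polynomial reductions.

### New results

Fix $\varepsilon\in(0,1)$. All reductions below are deterministic and run in polynomial time.

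**Theorem 1.** *Given rational weights $w$ on $K_n$, it is NP-hard to distinguish*

$$
\mathrm{ip}(w)\ge1\qquad\text{from}\qquad \mathrm{ip}(w)\le\frac1{(1-\varepsilon)\ln n}.
$$

*This holds even when all weights are nonpositive.*

For weights $c\ge0$, the *Max-Cut surplus* (or *gain*) is the maximum weight of a cut minus half the total weight. It equals $\frac12\mathrm{ip}(-c)$, so Theorem 1 applies to it.

**Theorem 2.** *For every sufficiently large fixed $k$, it is NP-hard to approximate Max-QP on $k$-partite graphs within $(2-\varepsilon)\ln k$, even when the partition is given.*

**Theorem 3.** *Given rational vectors $t_1,\dots,t_N$ spanning $\mathbb R^d$, with $d$ part of the input, it is NP-hard to approximate*

$$
\max\{\|x\|_2^2:\ |\langle t_i,x\rangle|\le1\text{ for all }i\}
$$

*within $(2-\varepsilon)\ln N$. It is also NP-hard to approximate the width of a set of $N$ points within $\sqrt{(2-\varepsilon)\ln N}$.*

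All the leading constants are optimal. The matching upper bounds are known [NRT, WY], and Section 6 gives a short proof of them. For fixed $k$, Theorem 2 is what Unique Games reductions lead one to expect [KO, Rag]. Our proofs do not use unique games. Their only complexity-theoretic input is the known hardness of Label Cover.

Section 7 gives consequences for unweighted graphs, correlation clustering and relaxations of the cut polytope.

### The idea

In Label Cover, the neighbours $v$ of a vertex $u$ should have labels that all project to one label of $u$. We encode the label of $v$ by a standard basis vector $a_v$.

A *test* at $u$ chooses a separate neighbour $v$ for each possible label $\sigma$ of $u$. It then adds up, with signs, the coordinates of $a_v$ that project to $\sigma$, over all $\sigma$. On a satisfying labelling exactly one summand is nonzero, so every test has value $\pm1$.

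If the instance has small value, then for any bounded vectors $a_v$ a random test at a typical $u$ is a sum of independent symmetric variables of tiny variance. Its even moments are essentially at least those of a Gaussian. Among $N$ suitable tests, one should therefore reach $\sqrt{2\ln N}$ standard deviations. The analysis uses only the squares of the coordinates, so cancellations play no role.

To keep the constant 2, we need an explicit family of tests that achieves this for all vectors simultaneously, with no loss in the exponent. Lemma 5 supplies it.

Distributing the labels of $u$ among its neighbours is inspired by the Set Cover reductions of Feige [F] and Moshkovitz [Mo]. Hashing into blocks and hitting combinatorial rectangles are familiar derandomization tools [RS, LLSZ]. The final passage to the cube penalizes the distance to a subspace and replicates variables, as in [ABHKS, WY].

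## 2. Label Cover

Let $q$ be a power of two and let $\mathbb F=\mathbb F_q$. A *$q$-game* consists of finite sets $U,V$ and, for every $(u,j)\in U\times\mathbb F$, a vertex $v(u,j)\in V$ and a map $\pi_{u,j}:\mathbb F\to\mathbb F$. We discard vertices of $V$ that are not of the form $v(u,j)$. The *value* of the game is

$$
\max_{f:U\to\mathbb F,\ g:V\to\mathbb F}\ \Pr_{u,j}\big[\pi_{u,j}(g(v(u,j)))=f(u)\big],
$$

where $u$ and $j$ are uniform. A *yes-instance* has value 1. A *no-instance* has value at most $(\ln q)^{-4}$.

**Lemma 4.** *It is NP-hard to distinguish yes-instances from no-instances in each of the following settings.*

*(a) $q$ is part of the input, is larger than any prescribed constant, and $|U|\le q$.*

*(b) $q$ is any sufficiently large fixed power of two.*

*Proof.* We only need to put known theorems into this form.

(a) Dinur and Steurer [DS], building on Moshkovitz and Raz [MR], proved the following. For every constant $c$, given a projection game of size $m$ with alphabet size at most $m$, it is NP-hard to distinguish value 1 from value at most $(\log m)^{-c}$. Take $c=5$. We may assume that $m$ is large. Their definition allows edge weights and partial projection maps, which we now remove.

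Choose a power of two $q_0\in[m^2,2m^2)$. Approximate the marginal distribution on $U$ by the uniform distribution on a list of $q_0$ vertices from its support. At each vertex, approximate the conditional distribution on edges by a list of $q_0$ edges in the same way. Each step has total variation error at most $m/q_0$.

Treat repeated vertices in the list as distinct. This does not change the value, because for fixed $g$ all copies have the same best label.

Make the map of the $j$-th edge at each vertex total by sending all labels outside its domain to a new symbol $\perp_j$. This adds at most $1/q_0$ to the value.

Finally, double every edge and enlarge both alphabets to size $q=2q_0$. New labels on $V$ behave like a fixed old label, and new labels on $U$ are not in the image of any map.

Value 1 is preserved throughout. In the other case the value is at most $(\log m)^{-5}+3/m\le(\ln q)^{-4}$.

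(b) By the PCP theorem and parallel repetition [Raz], in the form given in [F, Section 2], there is $\gamma>0$ with the following property. For each fixed $t$, it is NP-hard to distinguish value 1 from value at most $2^{-\gamma t}$ in projection games with alphabets of size at most $7^t$ and exactly $5^t$ edges at each $u\in U$.

Take $t=\lfloor\frac14\log_2q\rfloor$ and $q_0=q/2$. Keep $U$ unchanged, and treat the edges and alphabets as in (a). The value of a negative instance becomes at most $q^{-\Omega(1)}$. ∎

## 3. An explicit set that attains the Chernoff bound

Let $Z_1,\dots,Z_B$ be real functions on a finite set $\Omega$ with the uniform measure, and put

$$
\Psi(\lambda)=\sum_{b=1}^B\ln\mathbb E\,e^{\lambda Z_b}.
$$

The Chernoff method bounds the expected maximum of $\sum_bZ_b(\omega_b)$ over $e^L$ random points of $\Omega^B$ by $\inf_{\lambda>0}(\Psi(\lambda)+L)/\lambda$. The next lemma gives one explicit set, of nearly this size, that nearly attains the bound for all choices of the functions.

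**Lemma 5.** *Let $1/\eta\ge20$ and $B\ge3$ be integers. Put $L=B/\eta^2$, and let $|\Omega|=M=2^B$. In time $e^{O(L)}$ one can construct a set $\mathcal H\subseteq\Omega^B$ that contains every constant tuple, has size*

$$
|\mathcal H|\le e^{(1+2\eta)L-B},
$$

*and satisfies, for all $Z_1,\dots,Z_B:\Omega\to\mathbb R$,*

$$
\max_{(\omega_b)\in\mathcal H}\sum_bZ_b(\omega_b)\ \ge\ \inf_{\lambda>0}\frac{\Psi(\lambda)+(1-2\eta)L+B}{\lambda}.\tag{1}
$$

*Proof.* Identify $\Omega$ with the field of order $M$, and list its elements as $x_1,\dots,x_M$. Choose an integer $X\in[e^L,2e^L]$ and define

$$
\mathcal H=\Big\{(\alpha+\beta x_{j_1},\dots,\alpha+\beta x_{j_B}):\ \alpha,\beta\in\Omega,\ \ j_b\in[M],\ \ \prod_bj_b\le X\Big\}.
$$

Taking $\beta=0$ gives the constant tuples.

*Step 1: size.* The number of admissible tuples $(j_b)$ is at most

$$
\sum_{j_1,\dots,j_B\ge1}\Big(\frac X{j_1\cdots j_B}\Big)^{1+\eta}\le4e^{(1+\eta)L}(1+1/\eta)^B .
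$$

They can be listed by depth-first search. The bound on $|\mathcal H|$ follows from $4M^2\le e^{2B}$, from $3+\ln(1+1/\eta)\le1/\eta$, and from $B/\eta=\eta L$.

*Step 2: $\mathcal H$ meets every large rectangle.* Let $A_b\subseteq\Omega$ have density $p_b>0$, and suppose that $\sum_b\ln(1/p_b)\le L-2B$. We claim that $\mathcal H$ meets $A_1\times\dots\times A_B$.

Choose $\alpha$ and $\beta\ne0$ uniformly. The sequence $(\alpha+\beta x_j)_{j\le M}$ is a permutation of $\Omega$, and any two of its terms form a uniform pair of distinct elements. Let $J_b$ be the position of its first term in $A_b$.

Among the first $m$ terms, the number that lie in $A_b$ has mean $mp_b$ and variance at most $mp_b$. Chebyshev's inequality gives $\Pr[J_b>m]\le1/(mp_b)$ for integers $m\ge1$. Hence $\Pr[\ln(p_bJ_b)>y]\le2e^{-y}$ for all real $y\ge0$, and so $\mathbb E\ln(p_bJ_b)\le2$.

Summing over $b$ gives $\mathbb E\sum_b\ln J_b\le L$. Some choice of $\alpha,\beta$ therefore has $\prod_bJ_b\le e^L$, which proves the claim.

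*Step 3: choosing the rectangle.* Let $H$ be the left side of (1). List the values of $Z_b$ as $z_b(1)\ge\dots\ge z_b(M)$, and give the index $i$ the *cost* $c(i)=\ln(M/i)\in[0,B]$. Apply Step 2 to the sets on which the $Z_b$ take their $i_b$ largest values. This gives

$$
\sum_bc(i_b)\le L-2B\quad\Longrightarrow\quad\sum_bz_b(i_b)\le H.\tag{2}
$$

For $\tau>0$ put $m_b(\tau)=\max_i\,(\tau z_b(i)-c(i))$. Then $e^{\tau z_b(i)}\le e^{m_b(\tau)}M/i$ for every $i$. Also

$$
\frac1M\sum_{i=1}^M(M/i)^{1-\eta}\le\int_0^1y^{\eta-1}\,dy=\frac1\eta .
$$

Consequently

$$
\Psi((1-\eta)\tau)\le(1-\eta)\sum_bm_b(\tau)+B\ln(1/\eta).\tag{3}
$$

Now increase $\tau$ from $0$ to $\infty$, and keep for each $b$ an index $i_b$ attaining $m_b(\tau)$. For small $\tau$, every $i_b$ equals $M$ and the total cost is zero. Each $m_b$ is a maximum of finitely many affine functions. So finitely many changes of index suffice, and at the moment of a change both the old and the new index are maximizers. Perform simultaneous changes one at a time. Each change alters the total cost by at most $B$.

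Suppose first that the total cost never exceeds $L-2B$. Then (2) gives $\sum_bm_b(\tau)\le\tau H$ for every $\tau$. By (3), $\Psi(\lambda)\le\lambda H+B\ln(1/\eta)$ for all $\lambda>0$. Letting $\lambda\to\infty$ proves (1).

Otherwise, stop just before the first change that takes the total cost above $L-2B$. At this value of $\tau$, the current indices are maximizers and their total cost lies in $[L-3B,L-2B]$. By (2),

$$
\sum_bm_b(\tau)\le\tau H-(L-3B).
$$

Put $\lambda=(1-\eta)\tau$. Then (3) yields

$$
\lambda H\ \ge\ \Psi(\lambda)+(1-\eta)(L-3B)-B\ln(1/\eta)\ \ge\ \Psi(\lambda)+(1-2\eta)L+B,
$$

where the last step uses $4+\ln(1/\eta)\le1/\eta$. This proves (1). ∎

We also need a lower bound on exponential moments. It requires the summands to have small variance, but they need not be small pointwise.

**Lemma 6.** *Let $(Y_\sigma)$ be a finite family of $2r$-wise independent symmetric random variables whose sum $Z$ is also symmetric. Suppose that $\mathbb EY_\sigma^2\le p^*$ for all $\sigma$, and that $\sum_\sigma\mathbb EY_\sigma^2\ge\nu+rp^*$ for some $\nu>0$. Then*

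$$
\mathbb E\,e^{\lambda Z}\ge\tfrac12e^{\lambda^2\nu/2}\qquad\text{whenever }\lambda^2\nu\le r.
$$

*Proof.* Let $m\le r$ and expand $Z^{2m}$. By independence and symmetry, every monomial has nonnegative expectation. Keep only the monomials in which $m$ distinct indices each occur twice. This gives

$$
\mathbb EZ^{2m}\ge\frac{(2m)!}{2^mm!}\sum_{\substack{(\sigma_1,\dots,\sigma_m)\\ \text{distinct}}}\ \prod_{i=1}^m\mathbb EY_{\sigma_i}^2\ \ge\ \frac{(2m)!}{2^mm!}\,\nu^m .
$$

Since $Z$ is symmetric,

$$
\mathbb Ee^{\lambda Z}=\mathbb E\cosh(\lambda Z)\ge\sum_{m=0}^r\frac{(\lambda^2\nu/2)^m}{m!}.
$$

By Markov's inequality, a Poisson variable with mean $\lambda^2\nu/2\le r/2$ is at most $r$ with probability at least $1/2$. The last sum is therefore at least $\frac12e^{\lambda^2\nu/2}$. ∎

## 4. The tests

Fix $\eta$ such that $1/\eta\ge20$ is an integer. Given a $q$-game, set

$$
r=32/\eta^2,\qquad B=6r\log_2q,\qquad L=B/\eta^2,\qquad \Gamma=2(1-5\eta)L .
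$$

Thus $rB=32L$, and $L$ is a constant multiple of $\log_2q$. From now on, $q$ is sufficiently large in terms of $\eta$.

The variables are $a=(a_v)_{v\in V}$, with $a_v\in\mathbb R^{\mathbb F}$. Let $\mu_v=\Pr_{u,j}[v(u,j)=v]>0$, and put

$$
\|a\|_\mu^2=\sum_v\mu_v\|a_v\|_2^2 .
$$

**Proposition 7.** *In polynomial time one can construct, for every $u\in U$, a list $\mathcal T_u$ of $T$ linear forms in $a$ with integer coefficients, where $qT\le e^{(1+2\eta)L}$. With $R_u(a)=\max_{\varphi\in\mathcal T_u}|\varphi(a)|$, the following hold.*

*(i) For all $a,u,j$, we have $\|a_{v(u,j)}\|_2\le R_u(a)$.*

*(ii) In a yes-instance, there is $a$ with $\|a\|_\mu=1$ at which every form takes the value $\pm1$.*

*(iii) In a no-instance, every $a$ satisfies*

$$
\|a\|_\mu^2\le\frac1\Gamma+5L^2\,\mathbb E_u\big(R_u(a)-1\big)_+^2 .
$$

### Construction

Let $\chi(x)=(-1)^{\operatorname{Tr}x}$ be the standard additive character of $\mathbb F$. For $u\in U$, $\sigma\in\mathbb F$ and $(j,s,t)\in\mathbb F^3$, define the linear form

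$$
Y_{u,\sigma}(j,s,t)=\sum_{\ell:\ \pi_{u,j}(\ell)=\sigma}\chi(s\ell+t)\,a_{v(u,j)}(\ell).
$$

Let $\Omega$ be the set of triples of polynomials over $\mathbb F$ of degree less than $2r$. Then $|\Omega|=q^{6r}=2^B$. For uniform $\omega\in\Omega$, the values $\omega(\sigma)\in\mathbb F^3$, $\sigma\in\mathbb F$, are uniform and $2r$-wise independent. Let $\mathcal H\subseteq\Omega^B$ be the set from Lemma 5.

Fix a map $\psi:\mathbb F\to[B]$ all of whose fibres have size at least $\lfloor q/B\rfloor$. A *hash function* is one of the $q^2$ maps $h(\sigma)=\psi(\gamma\sigma+\gamma')$ indexed by $\gamma,\gamma'\in\mathbb F$. For a random hash function, the values $h(\sigma)$ are pairwise independent. Each equals $b$ with probability

$$
\rho_b=|\psi^{-1}(b)|/q\ \ge\ (1-\eta/3)/B .
$$

For every hash function $h$ and every $(\omega_1,\dots,\omega_B)\in\mathcal H$, the list $\mathcal T_u$ contains the form

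$$
\varphi=\sum_{\sigma\in\mathbb F}Y_{u,\sigma}\big(\omega_{h(\sigma)}(\sigma)\big).\tag{4}
$$

Thus $T=q^2|\mathcal H|$. Since $q^3\le e^B$, we have $qT\le e^{(1+2\eta)L}$. The construction takes polynomial time because $e^L=q^{O_\eta(1)}$.

### Proof of (i) and (ii)

Let every $\omega_b$ be the constant triple $(j,s,0)$. Then (4) becomes $\sum_\ell\chi(s\ell)a_{v(u,j)}(\ell)$. The mean of its square over $s\in\mathbb F$ is $\|a_{v(u,j)}\|_2^2$. This proves (i).

Let $f,g$ satisfy every constraint, and let $a_v$ be the indicator vector of $g(v)$. Then $\|a\|_\mu=1$. For every $(j,s,t)$, the value $Y_{u,\sigma}(j,s,t)$ is $\pm1$ if $\sigma=f(u)$ and is $0$ otherwise. So (4) equals $\pm1$, which proves (ii).

### Proof of (iii)

Fix $a$, write $R_u=R_u(a)$, and define

$$
p_u(\sigma)=\mathbb E_j\sum_{\ell:\ \pi_{u,j}(\ell)=\sigma}a_{v(u,j)}(\ell)^2,\qquad
P_u=\sum_\sigma p_u(\sigma),\qquad p_u^*=\max_\sigma p_u(\sigma).
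$$

Then $\mathbb E_uP_u=\|a\|_\mu^2$.

*Step 1: a local inequality.* We show that every $u$ satisfies

$$
P_u\le\frac{R_u^2}{2(1-3\eta)L}+L^2p_u^* .\tag{5}
$$

We may assume that $P_u>L^2p_u^*$.

For a random hash function $h$, the block mass $\sum_{h(\sigma)=b}p_u(\sigma)$ has mean $\rho_bP_u$ and variance at most $\rho_bp_u^*P_u$. By Chebyshev's inequality, the probability that some block has mass below $(1-\eta/3)\rho_bP_u$ is at most

$$
\sum_b\frac{9p_u^*}{\eta^2\rho_bP_u}\le\frac{18B^2}{\eta^2L^2}=18\eta^2<1 .
$$

We can therefore fix $h$ so that every block has mass at least $(1-2\eta/3)P_u/B$. Moreover,

$$
rp_u^*\le\frac{32P_u}{BL}\le\frac{\eta P_u}{3B}.
$$

So every block has mass at least $\nu+rp_u^*$, where $\nu=(1-\eta)P_u/B$.

Define functions on $\Omega$ by

$$
Z_b(\omega)=\sum_{\sigma:\ h(\sigma)=b}Y_{u,\sigma}(\omega(\sigma)).
$$

The summands are $2r$-wise independent. By orthogonality of characters, their second moments are $p_u(\sigma)$. Adding a constant of trace 1 to the third polynomial in $\omega$ negates all of them, so the summands and $Z_b$ are symmetric. Lemma 6 gives

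$$
\Psi(\lambda)\ge\tfrac12\lambda^2B\nu-B\qquad\text{for }0<\lambda\le\lambda_0:=\sqrt{r/\nu}.
$$

For $\lambda\le\lambda_0$, the quotient in (1) is therefore at least

$$
\frac{\lambda B\nu}2+\frac{(1-2\eta)L}\lambda\ \ge\ \sqrt{2(1-2\eta)LB\nu}.
$$

For $\lambda>\lambda_0$, use the convexity of $\Psi$ and $\Psi(0)=0$. The quotient is then at least

$$
\frac{\Psi(\lambda)}\lambda\ge\frac{\Psi(\lambda_0)}{\lambda_0}\ge\frac{rB}{4\lambda_0}=\sqrt{2LB\nu}.
$$

For each $(\omega_b)\in\mathcal H$, the sum $\sum_bZ_b(\omega_b)$ is the value of a form (4). Lemma 5 thus gives

$$
R_u^2\ge2(1-2\eta)LB\nu\ge2(1-3\eta)LP_u ,
$$

which proves (5).

*Step 2: decoding.* Put $e_u=(R_u-1)_+$, and let $\delta\le(\ln q)^{-4}$ be the value of the game. We show that

$$
\mathbb E_up_u^*\le4\delta+4\,\mathbb E_ue_u^2 .\tag{6}
$$

Let $f(u)$ maximize $p_u$, so that

$$
\mathbb E_up_u^*=\mathbb E_{u,j}\sum_{\ell:\ \pi_{u,j}(\ell)=f(u)}a_{v(u,j)}(\ell)^2 .
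$$

For each $v$ with $\|a_v\|_2\le2$, choose a random label $g(v)$ that equals $\ell$ with probability at least $a_v(\ell)^2/4$. Label the other vertices arbitrarily. The pair $(f,g)$ always satisfies at most a $\delta$ fraction of the constraints. Hence the pairs $(u,j)$ with $\|a_{v(u,j)}\|_2\le2$ contribute at most $4\delta$ to the expectation above.

For any other pair $(u,j)$, part (i) gives $R_u>2$. Its inner sum is then at most $R_u^2\le4e_u^2$. This proves (6).

*Step 3: conclusion.* We have $R_u^2\le(1+e_u)^2\le1+\eta+(1+1/\eta)e_u^2$. Averaging (5) over $u$ and using (6), we obtain

$$
\|a\|_\mu^2\le\frac{1+\eta}{2(1-3\eta)L}+4L^2\delta+5L^2\,\mathbb E_ue_u^2 .
$$

Since $L=O_\eta(\ln q)$, we have $4L^2\delta\le\eta/(2L)$ for large $q$. Finally, $(1+2\eta)/(1-3\eta)\le1/(1-5\eta)$. This proves (iii). ∎

## 5. Proofs of the theorems

Choose $\eta\le\varepsilon/20$ with $1/\eta$ an integer. Let $I$ index all the forms in all the lists $\mathcal T_u$, and put $N=|I|=|U|T$. Let $A$ be the linear map sending $a$ to the vector in $\mathbb R^I$ of values of these forms. By Proposition 7(i), $A$ is injective.

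### Proof of Theorem 3

Use Lemma 4(a). Then $N\le qT$, so $\ln(2N)\le(1+3\eta)L$. By Proposition 7,

$$
\max\{\|a\|_\mu^2:\ \|Aa\|_\infty\le1\}
$$

is at least $1$ in a yes-instance and at most $1/\Gamma$ in a no-instance.

Choose rationals $c_v$ with $\mu_v\le c_v^2\le(1+\eta)\mu_v$, and change variables to $x_v=c_va_v$. The constraints become $|\langle t_i,x\rangle|\le1$ for a spanning family of rational vectors $t_i$. The maxima of $\|x\|_2^2$ in the two cases are separated by a factor of at least

$$
\frac\Gamma{1+\eta}\ge2(1-9\eta)\ln(2N)>(2-\varepsilon)\ln(2N).
$$

This proves the first assertion. For the second, the set $\{\pm t_i\}$ has at most $2N$ points, and its width is

$$
2\min_{\|x\|_2=1}\max_i|\langle t_i,x\rangle|=\frac2{\max\{\|x\|_2:\ |\langle t_i,x\rangle|\le1\text{ for all }i\}} .\qquad∎
$$

### From slabs to the cube

For $y\in\mathbb R^I$ write $\|y\|_I^2=\frac1N\sum_iy_i^2$. Let $\Pi$ be the orthogonal projection onto the range of $A$, and define the linear map $a(y)$ by $Aa(y)=\Pi y$. Set $\Lambda=5L^2T$ and

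$$
\Phi(y)=\|a(y)\|_\mu^2-\Lambda\|y-\Pi y\|_I^2=y^{\mathsf T}Qy .
$$

The symmetric matrix $Q$ is rational and can be computed in polynomial time. The form $\Phi$ has three properties.

1. In a yes-instance, $\Phi(y)=1$ for some $y\in\{\pm1\}^I$. Take $y=Aa$, with $a$ from Proposition 7(ii).

2. In a no-instance, $\Phi(y)\le1/\Gamma$ for all $y\in[-1,1]^I$. Indeed, $(R_u(a(y))-1)_+^2$ is at most the sum of $(y-\Pi y)_i^2$ over the indices $i$ belonging to $u$. Hence $\mathbb E_u(R_u(a(y))-1)_+^2\le T\|y-\Pi y\|_I^2$, and Proposition 7(iii) applies.

3. In every instance, $|\Phi(y)|\le\Lambda\|y\|_I^2$ for all $y$. Indeed, Proposition 7(i) gives $\|a(y)\|_\mu^2\le\mathbb E_uR_u(a(y))^2\le T\|\Pi y\|_I^2$. In particular, every entry of $Q$ has absolute value at most $\Lambda/N$.

Let $k\ge qT$. For $x^1,\dots,x^k\in\{\pm1\}^I$ with average $\bar x$, define

$$
F(x)=\frac1{k^2}\sum_{c\ne c'}(x^c)^{\mathsf T}Qx^{c'}=\Phi(\bar x)-\frac1{k^2}\sum_c\Phi(x^c).
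$$

This is a Max-QP objective on a $k$-partite graph with $Nk$ vertices. By property 3,

$$
|F(x)-\Phi(\bar x)|\le\frac\Lambda k\le\frac{5L^2}q\le\frac\eta{3\Gamma}.\tag{7}
$$

Therefore

$$
\max F\ge1-\eta\ \ \text{in a yes-instance},\qquad \max F\le\frac{1+\eta}\Gamma\ \ \text{in a no-instance}.\tag{8}
$$

The ratio of these two bounds is at least $2(1-7\eta)L$.

### Proof of Theorem 2

Given a large $k$, choose the largest power of two $q$ with $e^{(1+2\eta)L}\le k$. Then $k\ge qT$. Doubling $q$ increases $L$ by a constant depending only on $\eta$, so $\ln k\le(1+3\eta)L$ when $k$ is large.

Apply the construction to the games of Lemma 4(b). The gap in (8) is at least

$$
2\,\frac{1-7\eta}{1+3\eta}\ln k>(2-\varepsilon)\ln k .\qquad∎
$$

### Proof of Theorem 1

Use Lemma 4(a) and take $k=qT$. To make all weights nonpositive, add $Nk$ variables that do not occur in $F$. There are now $n=2Nk$ variables. Put

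$$
F'(x)=F(x)-\frac\Lambda{Nk^2}\sum_{\alpha\ne\beta}x_\alpha x_\beta ,
$$

where the sum runs over all ordered pairs of distinct variables. By property 3, every coefficient of $F'$ is nonpositive.

On sign vectors, $\sum_{\alpha\ne\beta}x_\alpha x_\beta=(\sum_\alpha x_\alpha)^2-n$. So $F'\le F+2\Lambda/k$, with equality when $\sum_\alpha x_\alpha=0$. The new variables can always be chosen to make this sum zero. Thus $\max F'=\max F+2\Lambda/k$, and by (7) both bounds in (8) also hold for $F'$.

Since $N\le k\le e^{(1+2\eta)L}$, we have $\ln n\le2(1+3\eta)L$. The gap is therefore at least

$$
\frac{1-7\eta}{1+3\eta}\ln n>(1-\varepsilon)\ln n .
$$

Dividing $F'$ by $1-\eta$ gives the required weights. ∎

## 6. The matching upper bounds

The leading constants in this section are due to [NRT] and [WY]. We include a proof so that both sides of each threshold can be checked here.

**Proposition 8.** *The semidefinite relaxation has ratio at most*

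*(a) $2\ln(4N)$ for maximizing a quadratic form over a bounded intersection of $N$ symmetric slabs;*

*(b) $\ln n+O(1)$ for Max-QP on $n$ variables;*

*(c) $2\ln k+O(1)$ for Max-QP on $k$-partite graphs.*

*Proof.* We use the random vector of [NRT]. Given $X\succeq0$ and a symmetric matrix $C$, let $(o_j)$ be an orthonormal eigenbasis of $X^{1/2}CX^{1/2}$. Put $\xi=\sum_j\epsilon_jX^{1/2}o_j$, where the $\epsilon_j$ are independent uniform signs. Then $\xi^{\mathsf T}C\xi=\operatorname{tr}(CX)$ always. By Hoeffding's inequality,

$$
\Pr[|\langle t,\xi\rangle|>s]\le2e^{-s^2/2}\qquad\text{whenever }t^{\mathsf T}Xt\le1.\tag{9}
$$

(a) Let $C$ be the objective, and let $X\succeq0$ maximize $\operatorname{tr}(CX)$ subject to $t_i^{\mathsf T}Xt_i\le1$. By (9), the vector $\xi/\sqrt{2\ln(4N)}$ lies in all the slabs with probability at least $1/2$.

(b), (c) We may assume that $n$ and $k$ are large. Write the objective as $x^{\mathsf T}Wx$, with $W$ symmetric and of zero diagonal, and scale so that $\mathrm{sdp}=1$. Let $X$ be an optimal Gram matrix. Semidefinite duality gives a matrix $D=\operatorname{diag}(d_i)$ with

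$$
S:=D-W\succeq0,\qquad SX=0,\qquad d_i\ge0,\qquad\sum_id_i=1 .
$$

Take $C=D$. Then $\xi^{\mathsf T}D\xi=1$ and $S\xi=0$. Truncate the coordinates of $\xi$ to $[-s,s]$ to obtain $z$, and put $\zeta=\xi-z$. Then

$$
z^{\mathsf T}Wz=1-\sum_id_i(\xi_i^2-s^2)_+-\zeta^{\mathsf T}S\zeta .\tag{10}
$$

Integrating (9) gives

$$
\mathbb E(\xi_i^2-s^2)_+\le4e^{-s^2/2},\qquad
\mathbb E|\zeta_i|\le\frac2se^{-s^2/2},\qquad
\mathbb E\zeta_i^2\le\frac4{s^2}e^{-s^2/2}.
$$

For (b), take $s^2=\ln n$. Since $|S_{ij}|\le\sqrt{d_id_j}$, we have $(\zeta^{\mathsf T}S\zeta)^{1/2}\le\sum_i\sqrt{d_i}\,|\zeta_i|$. As $\sum_i\sqrt{d_i}\le\sqrt n$, the right side has mean at most $2/s$.

For (c), take $s^2=2\ln k$. Split $\zeta$ into its $k$ parts and apply Cauchy–Schwarz. This gives $\zeta^{\mathsf T}S\zeta\le k\sum_id_i\zeta_i^2$, which has mean at most $4/s^2$.

In both cases, Markov's inequality shows that (10) is at least $1-O(s^{-2})$ with probability at least $1/2$. The point $z/s\in[-1,1]^n$ then has value at least $1/(s^2+O(1))$. The objective is affine in each coordinate, so this point can be rounded to signs without loss. ∎

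For points $p_1,\dots,p_N$ of positive width $\Delta$, the number $(2/\Delta)^2$ is the maximum of $\|x\|_2^2$ over pairs $(x,y)\in\mathbb R^d\times\mathbb R$ with $|\langle p_i,x\rangle-y|\le1$ for all $i$. So part (a) approximates the width within $\sqrt{2\ln(4N)}$.

## 7. Consequences

The *maximum correlation* $\mathrm{corr}(w)$ is the maximum, over all partitions of the vertices, of the weight inside parts minus the weight between parts. Charikar and Wirth [CW] approximate it within $O(\log n)$.

**Corollary 9.** *There is $c>0$ such that each of the following is NP-hard to approximate within $c\ln n$: the maximum correlation of a weighted graph, and the Max-Cut surplus of a simple unweighted graph.*

*Proof.* Given $w$, find signs $x$ with $\sum w_{ij}x_ix_j\ge0$ greedily, and replace $w_{ij}$ by $w_{ij}x_ix_j$. This preserves $\mathrm{ip}(w)$ and makes the total weight nonnegative. For any partition, giving the parts independent random signs shows that the weight inside parts is at most $\mathrm{ip}(w)$. Hence $\mathrm{ip}(w)\le\mathrm{corr}(w)\le2\,\mathrm{ip}(w)$, and Theorem 1 gives the first claim.

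For the second, take $w\le0$ from Theorem 1 and scale so that $\max|w_{ij}|=1$. Then $\mathrm{ip}(w)\ge1$: give the ends of a heaviest edge opposite signs, and choose the other signs at random.

Choose a power of two $p\in[n^3,2n^3)$ and sets $S_{ij}\subseteq\mathbb F_p$ of size $\lfloor p|w_{ij}|\rfloor$. Form a graph on $[n]\times\mathbb F_p^3$ by joining $(i,y)$ to $(j,z)$, for $i<j$, when $y\cdot z\in S_{ij}$.

Expand the indicator of $S_{ij}$ in additive characters. Its coefficients have $\ell_1$-norm at most $\sqrt p$. For each nontrivial character $\chi'$, the matrix $(\chi'(y\cdot z))_{y,z}$ has operator norm $p^{3/2}$.

Now take any signing of the new graph, with averages $\bar x_i$ on the blocks. By the preceding estimates, the sum of the sign products over the edges between blocks $i$ and $j$ is within $2p^5$ of $p^6|w_{ij}|\bar x_i\bar x_j$. So $2p^{-6}$ times the surplus is within $1/n$ of $\mathrm{ip}(w)$. The graph has at most $8n^{10}$ vertices, which proves the claim. ∎

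Finally, we return to the polyhedral setting of [LV]. Let $\mathrm{CUT}_n\subseteq\mathcal E_n\subseteq\mathbb R^{\binom n2}$ be the cut polytope and the elliptope, in $\pm1$ coordinates.

**Corollary 10.** *Let $\mathcal F$ be a family of valid inequalities for the polytopes $\mathrm{CUT}_n$, with coefficients of $\mathrm{poly}(n)$ bits and with membership in NP. Let $\mathcal R_n$ be the set of points of $\mathcal E_n$ that satisfy all of them. Unless NP = coNP, for every $\varepsilon\in(0,1)$ there are infinitely many $n$ with*

$$
\mathcal R_n\not\subseteq(1-\varepsilon)\ln n\cdot\mathrm{CUT}_n .
$$

For example, $\mathcal F$ may contain all the clique-web inequalities of [LV], their permutations and switchings, and all facets supported on $O(\log n)$ points.

*Proof.* Suppose that the inclusion holds for all large $n$, and apply Theorem 1 with $\varepsilon/2$. In the negative case, $w\cdot x<1-\varepsilon/2$ throughout $\mathcal R_n$. By compactness and Helly's theorem, some $\binom n2+1$ or fewer inequalities of $\mathcal F$ already force this on $\mathcal E_n$.

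These inequalities and their membership witnesses form a certificate. It can be checked by solving a semidefinite program to accuracy $\varepsilon/8$. No such certificate is accepted when $\mathrm{ip}(w)\ge1$. Hence NP = coNP. ∎
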